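# THE STIFFNESS OF FRUSTRATED XY SPINS IN TWO DIMENSIONS TO ALL ORDERS IN TEMPERATURE

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the low temperature spin stiffness of the fully frustrated XY models on the triangular (FFTXY) and square (FFSQXY) lattices, with error bounds that hold in the thermodynamic limit. Vortices and chiral domain walls are eliminated scale by scale. What remains is a uniformly convex Hamiltonian for a real phase field, together with an error that vanishes as a large power of the system size. It follows that defects change the stiffness by at most $e^{-c/T}$, and that the spin wave series is its asymptotic expansion to every order in $T$. The first two terms are those obtained by Benakli, Zheng and Gabay from a variational approximation. Their formula is thus proved, and all its corrections in powers of $T$ are identified. The proof uses neither correlation inequalities nor duality.

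## INTRODUCTION

A fully frustrated XY magnet has two families of ground states, of opposite chirality [1]. Its thermal excitations are spin waves, vortices and walls between chiral domains. Benakli, Zheng and Gabay [2], following Villain's treatment of the ferromagnet [3], separated them into a long wavelength (LW) part and a defect part. For the LW part they built a variational scheme, the NSCHA, which retains the coupling of phase and chirality. It predicts a stiffness $\gamma_0(1-T/T_{c0})$ at low $T$, in agreement with simulations. They also argued for a single phase transition. Later work favours two [4], and we shall not discuss the critical region.

The NSCHA truncates an effective Hamiltonian, averages it in a Gaussian ensemble and omits defects. None of these steps comes with an error bound. The last is the most delicate. The stiffness involves a current correlation summed over the whole sample, so a small density of defects does not by itself imply a small correction. Free vortices of arbitrarily low density would destroy the stiffness.

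For ferromagnets much is known. The Kosterlitz–Thouless phase was established by Fröhlich and Spencer [5] and has since been described in detail [6]. Spin wave expansions of correlations at fixed distance are asymptotic [7]. The methods used there rest on positivity properties, such as Ginibre's inequalities or a positive dual height model, which frustration removes. For the FFTXY model, the energy of chiral walls has been analysed at zero temperature [8]. We know of no published estimate of the error in the NSCHA formula, or in any higher order of the stiffness expansion, that survives the thermodynamic limit.

We therefore have two aims. The first is to make the separation of LW excitations from defects exact. The second is to control the LW part to all orders, uniformly in the volume.

Several ingredients are borrowed. Multiscale counting comes from Ref. [5], isolated islands from Gács [9], and the re-expansion of small activities from Brydges and Yau [10]. Integration was used to restore convexity in gradient models without vortices in Ref. [11]. We also use Marton's transport argument [12] and fractional moments [13]. The expansion of the convex model combines stochastic quantization [14] with the linear response method of Ref. [15]. The step specific to this paper is to erase a defect whenever its own conditional weight is small. Convexity then holds by construction, and concentration of measure shows that almost nothing is left over.

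Section I defines the LW model and states the results. Section II eliminates the defects. Section III extracts the stiffness and compares it with the NSCHA. The two main estimates are proved in the appendices.

## I. THE LONG WAVELENGTH MODEL

### A. The frustrated Hamiltonians

We take a torus of $L\times L$ sites with bonds of unit length, and set $J=1$, $\beta=1/T$.

- For the FFTXY model $L$ is a multiple of 3, $\alpha=\pi/3$, and the area per site is $v=\sqrt3/2$.
- For the FFSQXY model $L$ is even, $\alpha=\pi/4$ and $v=1$.

Orient the set $E$ of bonds so that every plaquette $P$ is a directed cycle. The translations and rotations preserving this orientation form a group $\mathcal G$, which is transitive on $E$. For $\eta\in\mathbb R^E$ we write $|\eta|$ for the Euclidean norm, $|\eta|_S$ for the norm of its restriction to $S\subset E$, and $\operatorname{curl}\eta(P)=\sum_{e\in P}\eta_e$.

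Let $\mathbf u_e$ be the unit vector along $e$, and $u_e$ its horizontal component. A twist $t\in\mathbb R^2$ is described by $a(t)_e=t\cdot\mathbf u_e/L$. This field has zero curl and is orthogonal to gradients. The Hamiltonian is

$$H=\sum_e(\cos\alpha-\cos\psi_e),\qquad \psi=\nabla\theta-A+a(t).\tag1$$

Here $A_e=\pi$ on antiferromagnetic bonds and $A_e=0$ otherwise. All bonds of the triangular lattice are antiferromagnetic, and so are the horizontal bonds in alternate rows of the square lattice. The partition function $Z_L(t)=\int d\theta\,e^{-\beta H}$ is even in $t$. The stiffness is

$$\gamma_L(T)=-\frac Tv\,\partial_{t_1}^2\ln Z_L(0)=\frac1{vL^2}\Big\langle\sum_eu_e^2\cos\psi_e-\beta\Big(\sum_eu_e\sin\psi_e\Big)^2\Big\rangle .\tag2$$

Congruences will be modulo $2\pi$. On each plaquette $\sum\psi_e\equiv\pi$, and $\sum\cos\psi_e$ is maximal only if all $\psi_e\equiv\alpha$ or all $\psi_e\equiv-\alpha$. Indeed, this sum is a Hermitian form in the complex spins. Its top eigenspace is spanned by two plane waves whose wave numbers differ by $2\alpha$, and no proper mixture of them has constant modulus. We fix a ground state $\theta^0$ with $\nabla\theta^0-A\equiv\alpha$.

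### B. Convex spin waves

Put $w=\cos\alpha$ and fix a small $\delta>0$. Let $V$ be a smooth function on $\mathbb R$ such that $|V''-w|\le w/4$, $V''=w$ outside a bounded interval, and

$$V(x)=\cos\alpha-\cos(\alpha+x)-x\sin\alpha\qquad(|x|\le\delta).\tag3$$

The odd part of $V$ is the phase–chirality coupling of Ref. [2]. Given a function $W$ on $\mathbb R^E$, define

$$\mathcal H=\beta\sum_eV(\eta_e)-W(\eta),\qquad e^{-F_W(t)}=2\pi\int d\varphi\;e^{-\mathcal H(\nabla\varphi+a(t))},\tag4$$

where $\varphi$ is real and vanishes at one site. The LW model is the case $W=0$. Its stiffness is $\gamma_L^{LW}=(T/v)\,\partial_{t_1}^2F_0(0)$. Winding sectors are labelled by the lattice $\mathcal M$ of vectors $m$ with $m\cdot\mathbf u_e\in2\pi\mathbb Z$ for all $e$.

The following statements hold on both lattices for $T<T_0$ and $L\ge1000$. The constants $T_0,c>0$ do not depend on $L$.

**Theorem 1.** *There is a $\mathcal G$-invariant $C^2$ function $W$, with $|\partial_eW|\le e^{-c/T}$ and $\|\operatorname{Hess}W\|\le e^{-c/T}$ everywhere, such that for every twist $t$*

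$$\Big|Z_L(t)-\sum_{\sigma=\pm1}\sum_{m\in\mathcal M}e^{-F_W(\sigma t+m)}\Big|\le L^{-c/T}\,e^{-F_W(0)} .\tag5$$

**Theorem 2.** *The stiffness satisfies*

$$|\gamma_L(T)-\gamma_L^{LW}(T)|\le e^{-c/T}.\tag6$$

*Let $\gamma_j(L)$ be the coefficients of the spin wave (Laplace) expansion of (2) at fixed $L$. Each has a limit $\gamma_j$ as $L\to\infty$. For every $n$ there is a constant $C_n$, independent of $L$ and $T$, such that*

$$\Big|\gamma_L(T)-\sum_{j=0}^n\gamma_j(L)\,T^j\Big|\le C_nT^{n+1}.\tag7$$

Thus the limit $L\to\infty$ commutes with the expansion in $T$. Below, $c$ and $C$ denote positive constants independent of $L$, $T$ and the scale.

### C. Defects

Give each bond a sign $\sigma_e$ and a real number $\eta_e$ subject to

$$\psi_e\equiv\sigma_e(\alpha+\eta_e).\tag8$$

Let $\int dm_t$ denote integration over $\theta$ and summation over all solutions of (8). For almost every $\psi_e$, exactly one solution has $0<\alpha+\eta_e<\pi$. Hence $Z_L(t)=\int dm_t\prod_P(I_P+K_P)$, where

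$$\begin{aligned}I_P+K_P&=\prod_{e\in P}\mathbf 1(0<\alpha+\eta_e<\pi)\,e^{-\frac\beta2[\cos\alpha-\cos(\alpha+\eta_e)]},\\ I_P&=\mathbf 1(\sigma\text{ constant on }P,\ \operatorname{curl}\eta(P)=0)\prod_{e\in P}e^{-\frac\beta2V(\eta_e)} .\end{aligned}\tag9$$

Suppose $\sigma$ is constant on $P$ and all $|\eta_e|\le\delta$ there. Then (8) forces zero curl, the linear term of (3) cancels, and $K_P=0$. In every other case both lines of (9) are exponentially small, the first by the description of the plaquette maxima. So there is $c_1>0$ such that, for large $\beta$,

$$|K_P|\le\exp\Big(-c_1\beta-c_1\beta\sum_{e\in P}\eta_e^2\Big).\tag{10}$$

Expanding the product marks the plaquettes that carry a factor $K_P$. Vortex cores and chiral walls must be marked. Domains of either chirality need not be.

## II. ELIMINATION OF THE DEFECTS

We shall use three standard consequences of convexity [16]. Let $\mathcal A$ be an affine subspace of $\mathbb R^E$. Let $\mu_i\propto e^{-\mathcal H_i}$, $i=1,2$, be probability measures on $\mathcal A$, and suppose $\operatorname{Hess}\mathcal H_1\ge\kappa>0$ on $\mathbb R^E$.

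**(a)** If $f$ is 1-Lipschitz, then $\operatorname{Var}_{\mu_1}f\le1/\kappa$ and $\ln\mathbb E_{\mu_1}e^{\lambda f}\le\lambda\mathbb E_{\mu_1}f+\lambda^2/2\kappa$.

**(b)** The quadratic Wasserstein distance obeys $\mathcal W(\mu_1,\mu_2)^2\le\kappa^{-2}\,\mathbb E_{\mu_2}|\partial\mathcal H_1-\partial\mathcal H_2|^2$. This combines the logarithmic Sobolev and Talagrand inequalities.

**(c)** If $q$ is orthogonal to the directions of $\mathcal A$, Prékopa's theorem gives
$$\ln\int_{\mathcal A+q}e^{-\mathcal H_1}\le\ln\int_{\mathcal A}e^{-\mathcal H_1}-\mathbb E_{\mu_1}\langle\partial\mathcal H_1,q\rangle-\kappa|q|^2/2 .$$

### A. Marks and islands

Let $R_k=1000^{k+1}$, and define $k_*$ by $R_{k_*}\le L<R_{k_*+1}$. A *mark* is a plaquette together with a level $i\ge0$. Distances between marks are distances between plaquette centres. For a set $D$ of marks, $D_i$ is its part of level $i$, and $D^{\le i}$ its part of level at most $i$.

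For $0\le k\le k_*$ we construct an exact representation

$$Z_L(t)=\sum_{D=D^{\le k}}\int dm_t\;e^{W_k(\eta)}\,K_k(D)\prod_{P\notin D_0}I_P\tag{11}$$

with the following properties.

- $W_k$ is a sum of terms of range at most $R_k/50$.
- $K_k(D)$ depends on $(\sigma,\eta)$ within $R_k/2$ of $D$, and $K_k(\emptyset)=1$.
- $K_k$ factorizes over parts of $D$ that are more than $R_k$ apart.
- These functions are independent of $t$, covariant under $\mathcal G$, and unchanged by $\sigma\to-\sigma$.

We start from $W_0=0$ and $K_0(D)=\prod_{P\in D_0}K_P$. We write $\mathcal H_k$ for the Hamiltonian (4) with $W=W_k$, and $\nu_k$ for the probability measure proportional to $e^{-\mathcal H_k}$ on gradient fields.

Call a nonempty set $X$ of marks *$k$-small* if its levels are at most $k$ and its diameter is at most $R_k$. A *$k$-island* of $D$ is a $k$-small subset lying more than $100R_k$ from the rest of $D^{\le k}$. Distinct $k$-islands are disjoint.

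Let $n_i(D)$ be the largest number of marks of $D$ with mutual distances exceeding $R_i$. Put

$$N_k(D)=\sum_{i=0}^k\big[n_i(D)+(i+1)|D_i|\big],\qquad\varepsilon_i=e^{-\beta(b_0+bi)},\qquad\varepsilon_k(D)=\varepsilon_{k+1}e^{-\beta bN_k(D)/8}.\tag{12}$$

Here $b_0=c_1/3$, and the small constant $b$ is fixed in Appendix A. For large $\beta$,

$$\sum\varepsilon_k(D)\le\varepsilon_{k+1}/8.\tag{13}$$

The sum runs either over $k$-small sets with a mark at a given plaquette or, when $k=k_*$, over all nonempty $D$.

To prove (13), divide the torus at each scale $i$ into cells of diameter at most $R_i$, so that a ball of radius $R_{i+1}$ meets at most $C$ cells. The set $D$ meets at most $Cn_i(D)$ cells of scale $i$. Given these, there are at most $C^{n_i(D)}$ choices for the cells met at the next smaller scale, or for the plaquettes when $i=0$. There are boundedly many choices at scale $k$, and at most $4^{N_k(D)}$ ways to assign levels. Hence at most $C^N$ sets have $N_k(D)=N$, which gives (13).

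### B. From one scale to the next

Let $k<k_*$ and $R=R_k$. For a $k$-small set $X$, let $U$ be the set of sites within $3R$ of its barycentre. Bonds with an endpoint in $U$ are *inner*. The other bonds within $5R$ of the barycentre form the *ring* of $X$.

**Conditional weight.** Suppose $X$ is a $k$-island in a nonzero term of (11). Between radii $2R$ and $10R$, the sign $\sigma$ is constant and $\eta$ has zero curl. By (8), the circulation of $\eta$ around this annulus lies in $2\pi\mathbb Z$. We call restrictions of such fields $\eta$ to the ring *ring data*.

If the circulation is zero, the ring data are a gradient. Their curl-free extensions to the inner bonds form an affine space $\mathcal A$, whose directions are the $\nabla\varphi$ with $\varphi$ supported in $U$. In this case define

$$\rho_X=\frac{\int_{\rm in}dm_t\;e^{W_k}K_k(X)\prod_{P\notin X_0}I_P}{\int_{\rm in}dm_t\;e^{W_k}\prod_PI_P}.$$

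The integrals are over $\theta$ on $U$ and over $(\sigma,\eta)$ on inner bonds. Only factors involving these variables are kept. The denominator is an integral of $e^{-\mathcal H_k}$ over $\mathcal A$, and is positive.

The ratio $\rho_X$ is a function of the ring data alone. The twist can be gauged away in a disc, and the sign on the ring can be changed by $(\psi,\sigma)\to(-\psi,-\sigma)$.

Call ring data *good* if their circulation is zero and $|\rho_X|\le\varepsilon_k(X)$. Let $B_X$ be the set of all other ring data. In (11) insert $1=\mathbf 1_{\rm good}+\mathbf 1_{B_X}$ for every $k$-island. In the good term, integration over the inner variables allows us to erase $X$ and put the factor $f_X=\rho_X\mathbf 1_{\rm good}$ in its place.

**Smoothing.** No marks now remain near $X$. We may therefore replace $f_X$ by its conditional average $z_X$, with weight $e^{-\mathcal H_k}$, over the phases within $7R$ of the barycentre. This is a function of a gradient field in the disc of radius $8R$. We extend it to all fields by orthogonal projection onto the gradients of that disc. It satisfies

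$$|z_X|\le\varepsilon_k(X),\qquad|\partial z_X|\le C\beta^{1/2}R^2\varepsilon_k(X),\qquad\|\operatorname{Hess}z_X\|\le C\beta R^4\varepsilon_k(X).$$

To see this, consider a variation $\nabla h$, with $h$ vanishing at one site of the disc. Setting $h=0$ on the sites integrated over does not affect $z_X$. It gives a direction $\omega$ that vanishes on the ring and has $|\omega|\le CR^2|\nabla h|$. Derivatives along $\omega$ act only on $\mathcal H_k$.

With $J=\langle\partial\mathcal H_k,\omega\rangle$, the first derivative is $-\operatorname{Cov}(f_X,J)$. The second is the covariance of $f_X$ with $(J-\mathbb EJ)^2-\operatorname{Hess}\mathcal H_k(\omega,\omega)$. The bounds follow from (a), provided $c\beta\le\operatorname{Hess}\mathcal H_k\le C\beta$.

Now set $W_{k+1}=W_k+\sum_X\ln(1+z_X)$, the sum being over all $k$-small sets. By (13),

$$|\partial_e(W_{k+1}-W_k)|+\|\operatorname{Hess}(W_{k+1}-W_k)\|\le C\beta R_k^6\,\varepsilon_{k+1}\le\varepsilon_{k+1}^{1/2}.\tag{14}$$

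The same bound holds for the sum of the suprema of the new terms that involve a given bond. Since $\sum_i\varepsilon_i^{1/2}\le e^{-c\beta}$, we have $\beta w/2\le\operatorname{Hess}\mathcal H_k\le2\beta w$ at every stage.

**Re-expansion.** Let $D'$ be the set of marks that were not erased. Call two sets *far* if their distance exceeds $100R$. The erased islands can be any family $\Gamma$ of $k$-small sets that are far from $D'$ and from one another. Their weight is $\prod_{X\in\Gamma}z_X$.

By Möbius inversion, write $\mathbf 1(\Gamma\text{ is mutually far})=\sum_{\Delta\subset\Gamma}\mu(\Delta)$. The function $\mu$ vanishes when $|\Delta|=1$, factorizes over far subfamilies, and obeys $|\mu(\Delta)|\le2^{|\Delta|}$. The sum over $\Gamma$ then equals $e^{W_{k+1}-W_k}$ times

$$\prod_{X\text{ not far from }D'}\frac1{1+z_X}\;\sum_{\Delta\text{ far from }D'}\mu(\Delta)\prod_{X\in\Delta}\frac{z_X}{1+z_X}.\tag{15}$$

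In each $X\in\Delta$ choose one mark, giving each choice the weight $1/|X|$. Let $Y$ be the set of plaquettes chosen, and regard them as marks of level $k+1$. Grouping terms by $Y$ writes (15) as $\sum_YG(D',Y)$. Define

$$K_{k+1}(D'\cup Y)=K_k(D')\,G(D',Y)\prod_{k\text{-islands }X\text{ of }D'}\mathbf 1_{B_X}.$$

This gives (11) at stage $k+1$. The new factors depend on bonds within $110R$ of $D'\cup Y$, and they factorize over parts more than $300R$ apart. Every operation respects the symmetries. All the listed properties are therefore reproduced.

### C. The defects that remain

By (13), the first product in (15) is at most $\exp(CR_k^2\varepsilon_{k+1}|D'|)$. The part of the sum in (15) in which each $x\in Y$ is chosen $m_x$ times is at most $\prod_x(\varepsilon_{k+1}/2)^{m_x}/m_x!$ in absolute value. For $Y\neq\emptyset$ we have $m_x\ge1$ and $\sum m_x\ge2$. Summing over the $m_x$ gives at most $\varepsilon_{k+1}^{\max(2,|Y|)}\le\varepsilon_{k+1}^{1+|Y|/2}$. By induction,

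$$|K_k(D)|\le e^{|D|}\prod_{P\in D_0}|K_P|\prod_{i\ge1,\ D_i\ne\emptyset}\varepsilon_i^{1+|D_i|/2}\;\prod_{i<k}\ \prod_{i\text{-islands }X}\mathbf 1_{B_X}.\tag{16}$$

A surviving defect thus has bad ring data at every scale on which it is isolated. Appendix A shows that each such scale costs a factor $e^{-c\beta}$. The outcome is the following.

**Proposition.** *At stage $k_*$, the term of (11) belonging to a nonempty set $D$ has absolute value at most $\varepsilon_{k_*}(D)\,e^{-F_W(0)}$, where $W=W_{k_*}$.*

Theorem 1 follows. In the term $D=\emptyset$, the sign $\sigma$ is constant, $\eta$ has zero curl, and (8) reads $\eta\equiv\nabla(\sigma\theta-\theta^0)+\sigma a(t)$. Thus $\eta=\nabla\varphi+a(\sigma t+m)$ with $m\in\mathcal M$, and this term is the sum in (5). By the Proposition and (13), the other terms add up to at most $\varepsilon_{k_*+1}e^{-F_W(0)}$. Finally $\varepsilon_{k_*+1}\le L^{-c\beta}$, and (14) gives the bounds on $W$. ∎

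## III. EXACT STIFFNESS VERSUS NSCHA

We first prove (6). From now on primes denote derivatives in $t_1$. Appendix B shows that, for some $\zeta>0$,

$$|F_W''(t)-F_0''(0)|\le C\beta\big(\beta^{1/2}|t|/L+e^{-c\beta}\big)^{\zeta}.\tag{17}$$

Let $\widetilde Z(t)$ be the sum in (5). By (c), $\operatorname{Hess}F_W\ge c\beta$, and direct differentiation gives $\operatorname{Hess}F_W\le C\beta$. Rotation invariance gives $\partial F_W(0)=0$. For $|t|\le1$ the sectors $m\ne0$ are therefore exponentially small, together with their first two derivatives. Hence

$$\widetilde Z''(t)/\widetilde Z(0)=-\tfrac12\big[F_W''(t)+F_W''(-t)\big]+O(\beta^2|t|^2+e^{-c\beta}).$$

We compare $Z_L$ and $\widetilde Z$ by a finite difference. Let $\epsilon=L^{-c\beta}$ be the relative error in (5), and take a horizontal twist of size $h=\epsilon^{1/4}$. The first four $t_1$-derivatives of $H$ are $O(L)$, and $\beta Lh\le1$. Since $Z_L$ is even,

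$$\frac{Z_L''(0)}{Z_L(0)}=\frac2{h^2}\Big(\frac{Z_L(h)}{Z_L(0)}-1\Big)+O(\beta^4L^4h^2)=\frac2{h^2}\Big(\frac{\widetilde Z(h)}{\widetilde Z(0)}-1\Big)+O(\beta^4L^4\epsilon^{1/2}).$$

For large $\beta$ the last error is $O(e^{-c\beta})$, uniformly in $L$. Since $\widetilde Z$ is even, its difference quotient is an average of $\widetilde Z''(t)/\widetilde Z(0)$ over $|t|\le h$. By (17) it equals $-F_0''(0)+O(e^{-c\beta})$. This proves (6).

Appendix B also shows that $\gamma_L^{LW}$ has an expansion in powers of $T$, uniform in $L$, with convergent coefficients. By (6) it is an expansion of $\gamma_L$ as well. Asymptotic series at fixed $L$ are unique, so its coefficients are the $\gamma_j(L)$. Theorem 2 is proved. ∎

Let $\gamma(T)$ be any limit point of $\gamma_L(T)$ as $L\to\infty$. With the first order coefficient computed in Appendix B, we obtain:

- for the triangular lattice,
$$\gamma(T)=\frac{\sqrt3}2\Big[1-\Big(\frac43-\frac{3\sqrt3}{2\pi}\Big)T\Big]+\sum_{j=2}^n\gamma_jT^j+O(T^{n+1});$$
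- for the square lattice,
$$\gamma(T)=\frac1{\sqrt2}\Big[1-\frac1{\sqrt2}\Big(1-\frac1\pi\Big)T\Big]+\sum_{j=2}^n\gamma_jT^j+O(T^{n+1}).$$

The first two terms are exactly $\gamma_0(1-T/T_{c0})$ with the values of Ref. [2].

Every further coefficient can be computed by Laplace's method at fixed $L$, followed by $L\to\infty$. For example, let $\eta^t$ minimize $\sum V(\eta_e)$ over the fields $\nabla\varphi+a(t)$. Put $w_e=\cos(\alpha+\eta^t_e)$, $s_e=\sin(\alpha+\eta_e^t)$ and $\mathsf C=\nabla(\nabla^*\operatorname{diag}(w_e)\nabla)^{-1}\nabla^*$. For small $t$ the cubic and quartic vertices are $-s_ex^3/6$ and $-w_ex^4/24$. Wick's rule gives

$$\gamma_2=-\frac1v\lim_{L\to\infty}\partial_{t_1}^2\Big[\frac18\sum_ew_e\mathsf C_{ee}^2+\sum_{e,e'}s_es_{e'}\Big(\frac{\mathsf C_{ee'}^3}{12}+\frac{\mathsf C_{ee}\mathsf C_{ee'}\mathsf C_{e'e'}}8\Big)\Big]_{t=0}.$$

The proof also covers the ferromagnet. One sets $A=0$ and $\alpha=0$, drops $\sigma$, and uses the condition $|\eta_e|<\pi$ in (9). On the square lattice the series then begins with the familiar $1-T/4$ [17].

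In summary, the division into LW excitations and defects proposed in Ref. [2] can be made exact at low temperature, by the same argument on both lattices. Defects add an exponentially small term to a convex phase Hamiltonian, and they are invisible in the stiffness at every order in $T$. We have not estimated $T_0$, which is very small in this proof, and we do not claim that the series converges.

## APPENDIX A

Here we prove the Proposition. Let $r>0$ be small. For a $k$-small set $X$ with $k<k_*$, define

$$d_X(\eta)=\min\big(r,\ \operatorname{dist}(\eta|_{\rm ring},B_X)\big).$$

We shall prove by induction on $k$ that

$$\mathbb E_{\nu_l}\,d_X\ge r/2\qquad(k\le l\le k_*).\tag{A1}$$

Assume (A1) at all stages below $k$. We treat two cases together.

- *Disc.* Here $k<k_*$ and $D$ is $k$-small. Sample $\eta^*$ from $\nu_k$. Let $\rho^*$ be the supremum of $|\rho_D|$ over gradient ring data within distance $r$ of those of $\eta^*$.
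- *Torus.* Here $k=k_*$, $D\neq\emptyset$ is arbitrary, all bonds are inner, and $\mathcal A$ is the space of all gradients. Let $\rho^*$ be the absolute value of the term $D$ of (11), divided by $e^{-F_W(0)}$.

Let $\iota$ be the total number of $i$-islands of $D$, summed over $i<k$. In Steps 1–3 the constants do not depend on $r$ or $b$. The inverse temperature is chosen last.

**Step 1: removal of the chirality.** Let $S$ be the set of bonds sharing a site with a plaquette of $D_0$, so that $|S|\le C|D_0|$. The sign $\sigma$ is constant on each plaquette outside $D_0$. Hence at most $2^{|S|+1}$ sign patterns contribute. Fix one. In the disc case take $a=0$, and $\sigma=+1$ on the ring.

At a site $x$ lying on no plaquette of $D_0$, all bonds have the same sign, which we call $\sigma_x$. At the other sites put $\sigma_x=1$. The substitution $\vartheta_x=\sigma_x\theta_x-\theta^0_x$ preserves the measure and turns (8) into

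$$\eta_e\equiv\nabla\vartheta_e+\sigma_ea_e\qquad(e\notin S).\tag{A2}$$

The ring of an $i$-island lies at distance between $R_i$ and $6R_i$ from $D^{\le i}$. The $\iota$ rings in (16) therefore avoid $S$. Rings of different levels are disjoint for the same reason, and rings of the same level are disjoint because the islands are isolated. Also, changing $\eta$ on $S$ changes $W_k$ by at most $|S|$.

By (9) and (10), each bond of $S$ carries a Gaussian factor, whose sum over $\eta_e$ is at most $C$. We perform these sums. We then reintroduce a variable $\eta_e$ on each bond of $S$, now obeying the congruence (A2), by means of

$$1\le e^{C\tau\beta}\sum_{\eta_e}e^{-\tau\beta V(\eta_e)}.$$

Fix $\tau\in(0,1)$ so small that $C\tau|S|\le c_1|D_0|/2$. The resulting Hamiltonian is

$$\mathcal H^S=\mathcal H_k-(1-\tau)\beta\sum_{e\in S}V(\eta_e),$$

and $c\beta\le\operatorname{Hess}\mathcal H^S\le C\beta$. We keep the zero curl condition only on plaquettes with no bond in $S$.

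The integration now runs over a countable union of spaces $\mathcal A+q$. We choose $q$ supported on inner bonds and orthogonal to the directions of $\mathcal A$. The set of these $q$ does not depend on the ring data. The ratio we wish to bound is at most the maximum over sign patterns of

$$C^{|D|}\,\Theta(D)\sum_qM_q,\qquad\Theta(D)=\prod_{i\ge0,\ D_i\neq\emptyset}\varepsilon_i^{1+|D_i|/2},\qquad M_q=\frac{\int_{\mathcal A+q}e^{-\mathcal H^S}\prod_X\mathbf 1_{B_X}}{\int_{\mathcal A}e^{-\mathcal H_k}} .\tag{A3}$$

We used $e^{-c_1\beta|D_0|/2}\le\varepsilon_0^{1+|D_0|/2}$ for $D_0\ne\emptyset$.

The curl of $q$ is supported on a fixed set of at most $C|D|$ plaquettes. On each of them it lies in a fixed coset of $2\pi\mathbb Z$. In the disc the curl determines $q$. On the torus it determines $q$ up to $a(m)$, $m\in\mathcal M$. Since $|q|$ controls both the curl and the component of $q$ along the twists, for any fixed $c'>0$ and large $\beta$ we have

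$$\sum_qe^{-c'\beta|q|^2}\le C^{|D|}.\tag{A4}$$

**Step 2: one vortex sector.** In the disc case, let $\nu^*$ be the conditional law of $\nu_k$ given that $\eta=\eta^*$ off the inner bonds. It lives on an affine space $\mathcal A^*$. By the usual $H^1$ extension from an annulus of fixed aspect ratio, a gradient of norm at most $r$ on the ring extends to a gradient $\omega$ on the disc with $|\omega|\le Cr$. Put $\omega=0$ elsewhere. We may take $\mathcal A=\mathcal A^*+\omega$, since terms of $\mathcal H_k$ with no inner bond cancel in $M_q$. On the torus put $\nu^*=\nu_k$ and $\omega=0$.

Write $\mathbb E^*$ for the mean under $\nu^*$, and set $y=r+(\mathbb E^*|\eta|_S^2)^{1/2}$. Let $\pi_q$ be the probability measure proportional to $e^{-\mathcal H^S}$ on $\mathcal A+q$. We have

$$|\partial\mathcal H^S(\eta+\omega+q)-\partial\mathcal H_k(\eta)|\le C\beta(r+|q|+|\eta|_S),$$

so (b) gives

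$$\mathcal W(\pi_q,\nu^*)\le C(y+|q|).\tag{A5}$$

Let $f=\iota^{-1/2}\sum_Xd_X$, summed over the $\iota$ islands, with $f=0$ if $\iota=0$. The rings are disjoint, so $f$ is 1-Lipschitz. Moreover $\prod\mathbf 1_{B_X}\le e^{-\lambda f}$ for every $\lambda\ge0$. Jensen's inequality, (c) and (a), each combined with (A5), give respectively

$$\begin{aligned}\ln\frac{\int_{\mathcal A}e^{-\mathcal H^S}}{\int_{\mathcal A}e^{-\mathcal H_k}}&\le\mathbb E_{\pi_0}(\mathcal H_k-\mathcal H^S)\le C\beta y^2,\\ \ln\frac{\int_{\mathcal A+q}e^{-\mathcal H^S}}{\int_{\mathcal A}e^{-\mathcal H^S}}&\le-\mathbb E^*\langle\partial\mathcal H_k,q\rangle+C\beta y|q|-c\beta|q|^2,\\ \ln\mathbb E_{\pi_q}e^{-\lambda f}&\le-\lambda\mathbb E^*f+C\lambda(y+|q|)+C\lambda^2/\beta .\end{aligned}$$

Add these lines and use Young's inequality on the cross terms. For all the ring data entering $\rho^*$ we obtain

$$\ln M_q\le\mathbb E^*\Phi+C\beta r^2+C\lambda^2/\beta-c\beta|q|^2,\qquad\Phi=C\beta|\eta|_S^2-\langle\partial\mathcal H_k,q\rangle-\lambda f .\tag{A6}$$

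**Step 3: average over the surroundings.** Let $\mathbb E$ denote the mean under $\nu_k$. Since $\mathcal G$ is transitive on bonds, $\mathbb E\eta_e$ and $j=\mathbb E\,\partial_e\mathcal H_k$ do not depend on $e$. Zero curl forces $\mathbb E\eta_e=0$. Then (a) gives $\mathbb E\eta_e^2\le C/\beta$, and so $|j|\le C\sqrt\beta$. Each bond belongs to two plaquettes, whence

$$|\mathbb E\langle\partial\mathcal H_k,q\rangle|=\frac{|j|}2\Big|\sum_P\operatorname{curl}q(P)\Big|\le C\sqrt{\beta|D|}\;|q| .$$

The induction hypothesis gives $\mathbb Ef\ge r\sqrt\iota/2$.

The functions $|\eta|_S$ and $f$ are 1-Lipschitz, and $\langle\partial\mathcal H_k,q\rangle$ is $C\beta|q|$-Lipschitz. Let $s\in(0,1)$ be small. The Gaussian tail implied by (a) gives $\mathbb E\exp(2sC\beta|\eta|_S^2)\le e^{C|D|}$. By the inequalities of Jensen and Cauchy–Schwarz, and (a) again,

$$\ln\mathbb E\,e^{s\mathbb E^*\Phi}\le\ln\mathbb E\,e^{s\Phi}\le C|D|+Cs\sqrt{\beta|D|}\,|q|-\tfrac12s\lambda r\sqrt\iota+Cs^2(\beta|q|^2+\lambda^2/\beta).$$

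Fix $s$ so small that the terms in $|q|$ are absorbed by the last term of (A6), at a further cost $C|D|$. Choose $\lambda$ to be a small fixed multiple of $\beta r\sqrt\iota$. Then

$$\mathbb E\,(\sup M_q)^s\le\exp\big[C|D|+s\beta(C_1r^2-c_2r^2\iota-c|q|^2)\big]$$

for some constants $C_1,c_2>0$. Using $(\sum M_q)^s\le\sum M_q^s$, (A3) and (A4), we find

$$\big(\mathbb E\,\rho^{*s}\big)^{1/s}\le\Theta(D)\exp\big(C|D|+C_1\beta r^2-c_2\beta r^2\iota\big).\tag{A7}$$

**Step 4: counting scales.** Put $m_i=n_i(D^{\le i})$. For $x\in D^{\le i}$, consider the marks of $D^{\le i}$ within $101R_i$ of $x$. Either they form an $i$-island, or two of them are more than $R_i$ apart. Apply this to a largest $R_{i+1}$-separated subset of $D^{\le i}$. If $\iota_i$ is the number of $i$-islands, we get $2n_{i+1}(D^{\le i})\le m_i+\iota_i$. Hence

$$2m_{i+1}\le m_i+\iota_i+2|D_{i+1}|,\qquad\text{and so}\qquad\sum_{i\le k}m_i\le2|D|+\iota .$$

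Let $i_0$ be the lowest level present in $D$. We have $m_i\ge1$ for $i\ge i_0$, and $n_i(D)\le m_i+\sum_{l>i}|D_l|$. Therefore

$$k+1-i_0\le2|D|+\iota,\qquad N_k(D)\le3|D|+\iota+2\sum_ii|D_i| .$$

The first inequality yields

$$\Theta(D)\le\varepsilon_{i_0}\prod_i\varepsilon_i^{|D_i|/2}\le\varepsilon_{k+1}\exp\Big[\beta b(2|D|+\iota)-\frac\beta2\sum_i(b_0+bi)|D_i|\Big].$$

Choose $r$ with $C_1r^2\le b_0/8$, and small enough for Step 5. Then set $b=\min(b_0/32,\,c_2r^2/2)$. For large $\beta$, (A7) becomes

$$\big(\mathbb E\,\rho^{*s}\big)^{1/s}\le\varepsilon_{k+1}\exp\Big[-\beta\Big(\frac{b_0}4|D|+b\iota+\frac b2\sum_ii|D_i|\Big)\Big]\le\varepsilon_{k+1}e^{-\beta bN_k(D)/4}.\tag{A8}$$

On the torus $\rho^*$ is a number, and (A8) is the Proposition.

**Step 5: closing the induction.** In the disc case, (A8) and Markov's inequality give

$$\nu_k\big(\rho^*>\varepsilon_k(D)\big)\le e^{-s\beta b/8}\le1/4 .$$

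The ring contains at least $cR_k$ disjoint circuits around $U$, each of length at most $CR_k$. By Cauchy–Schwarz, ring data of nonzero circulation are at distance at least an absolute constant from every gradient. Take $r$ below this constant. Then $d_D(\eta^*)<r$ implies $\rho^*>\varepsilon_k(D)$, and so $\mathbb E_{\nu_k}d_D\ge3r/4$.

For $l>k$, (b) and (14) give $\mathcal W(\nu_l,\nu_k)\le C|E|^{1/2}\varepsilon_{k+1}^{1/2}$. The average of $d_D$ over $\mathcal G$ has Lipschitz constant at most $CR_k|E|^{-1/2}$, because each bond lies in at most $CR_k^2$ images of the ring. Both measures are $\mathcal G$-invariant, so

$$|\mathbb E_{\nu_l}d_D-\mathbb E_{\nu_k}d_D|\le CR_k\,\varepsilon_{k+1}^{1/2}\le r/4 .$$

This proves (A1) at stage $k$. No hypothesis is needed for $k=0$, since then $\iota=0$. ∎

## APPENDIX B

Here we prove (17), expand $\gamma_L^{LW}$ uniformly in $L$, and compute the first order term.

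**A formula for the stiffness.** Let $\Pi$ be the orthogonal projection onto gradients. We use the discrete Calderón–Zygmund inequality: for $1<p<\infty$, the norm of $\Pi$ on $\ell^p(E)$ is bounded uniformly in $L$. It follows from the Marcinkiewicz multiplier theorem and transference [18].

Put $g=\sqrt{T/w}$ and $\eta=g\xi$. The $\xi$-gradient of $\mathcal H$ is $\xi+\mathcal N(\xi)$, where

$$\mathcal N(\xi)_e=n_g(\xi_e)-g\,\partial_eW(g\xi),\qquad n_g(x)=\frac{V'(gx)}{wg}-x .$$

Write $\dot n_g$ and $\dot{\mathcal N}$ for the derivatives. Then $|\dot n_g|\le1/4$ and $\|\dot{\mathcal N}\|\le1/2$.

The measure (4) is the invariant law of $d\xi=-\Pi(\xi+\mathcal N(\xi))\,ds+\sqrt2\,\Pi\,dB$, where $B$ is a standard Brownian motion in $\mathbb R^E$. The stationary solution obeys

$$\xi=a(t)/g+\chi-\mathcal K\mathcal N(\xi),\qquad(\mathcal KY)(s)=\int_{-\infty}^se^{s'-s}\,\Pi Y(s')\,ds' .\tag{B1}$$

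Here $\chi$ is the centred Gaussian process with covariance $e^{-|s-s'|}\Pi$. Equation (B1) is a contraction and can be differentiated in $t_1$. Doing so in $F_W'=\mathbb E\langle u,\xi+\mathcal N(\xi)\rangle/gL$, and setting $y=gL\,\partial\xi/\partial t_1$, gives

$$\frac TvF_W''(t)=\frac w{vL^2}\,\mathbb E\langle u,(1+\dot{\mathcal N}(\xi))y\rangle,\qquad y=u-\mathcal K\dot{\mathcal N}(\xi)y .\tag{B2}$$

For stationary processes put $\|Y\|_p^p=|E|^{-1}\sum_e\mathbb E|Y_e(0)|^p$. The operator $\mathcal K$ is bounded for $1<p<\infty$, uniformly in $L$, and its norm is at most 1 for $p=2$. By interpolation, its norm is at most 2 for some $p_0>2$.

**Proof of (17).** Let $\xi^0,y^0$ be the solutions for $W=0$ and $t=0$, driven by the same noise. Then $\|y^0\|_{p_0}\le2$, and (B1) gives

$$\|\xi-\xi^0\|_2\le C\big(|t|/gL+e^{-c\beta}\big).$$

We have $|\dot n_g(x)-\dot n_g(\tilde x)|\le C\min(1,|x-\tilde x|)$. Hölder's inequality therefore gives, for $p>2$,

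$$\|(\dot n_g(\xi)-\dot n_g(\tilde\xi))Y\|_2\le C\|\xi-\tilde\xi\|_2^{1-2/p}\,\|Y\|_p .\tag{B3}$$

Subtracting the equations for $y$ and $y^0$ yields

$$\|y-y^0\|_2\le2\|(\dot{\mathcal N}(\xi)-\dot n_g(\xi^0))y^0\|_2\le C\|\xi-\xi^0\|_2^{1-2/p_0}+Ce^{-c\beta}.$$

Inserting these bounds in (B2) proves (17) with $\zeta=1-2/p_0$.

**Expansion to all orders.** Now let $W=0$ and $t=0$. Solve (B1) and (B2) as formal series $\sum g^j\xi_j$ and $\sum g^jy_j$. Each coefficient is obtained from $\chi$ and $u$ by finitely many sums, bondwise products and applications of $\mathcal K$. All its norms $\|\cdot\|_p$ with $p<\infty$ are thus bounded uniformly in $L$.

Every derivative of $V$ of order two or more is bounded. By Taylor's formula, the partial sums $\xi^{(m)},y^{(m)}$ satisfy their equations up to $O(g^{m+1})$ in $\|\cdot\|_2$. The contraction property, followed by (B3) with $p=4$ and $Y=y^{(m)}$, gives

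$$\|\xi-\xi^{(m)}\|_2\le C_mg^{m+1},\qquad\|y-y^{(m)}\|_2\le C_mg^{(m+1)/2}.$$

Since $m$ is arbitrary, (B2) has an expansion to every order in $g$, with coefficients and remainders bounded uniformly in $L$. Odd powers of $g$ multiply odd functionals of $\chi$ and have zero mean. The series is therefore in powers of $T$.

**Limit of the coefficients.** In any of these expressions $Y$, including $\chi$, replace $\Pi$ by the finite range operator $\Pi_\ell=1-(1-\nabla\nabla^*/12)^\ell$. Call the result $Y^\ell$. Its one-bond moments are independent of $L$ once $L$ is large. It suffices to show that $\lim_\ell\limsup_L\|Y-Y^\ell\|_p=0$ for all $p$.

The case $p=2$ is enough, because all moments of Gaussian polynomials of bounded degree are comparable. We argue by induction on the expression. Products and time integrals are handled by the inequalities of Hölder and Minkowski. For the projection,

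$$\|\Pi Y-\Pi_\ell Y^\ell\|_2\le\|Y-Y^\ell\|_2+\|Y-Y^{\ell_0}\|_2+\|(\Pi-\Pi_\ell)Y^{\ell_0}\|_2 .$$

For fixed $\ell_0$, the fluctuating part of $Y^{\ell_0}$ has a bounded spectral density, and its mean consists of finitely many fixed Fourier modes. The symbol of $\Pi-\Pi_\ell$ is bounded, vanishes at zero momentum, and tends to zero uniformly away from it. By Plancherel's identity the last term vanishes as $L\to\infty$ and then $\ell\to\infty$. Finally let $\ell_0\to\infty$. The same Fourier argument, applied to the noise, starts the induction at $\chi$.

**First order.** We have $\dot n_g(x)=-gx\tan\alpha-g^2x^2/2+\cdots$. Hence $\xi_1=\frac12\tan\alpha\,\mathcal K(\chi^2)$ and $y_1=\tan\alpha\,\mathcal K(u\chi)$. The projection $\Pi$ annihilates $u$ and the constant field. So $\langle u,y\rangle=|u|^2$ and $\mathbb E\xi_1=0$. Equation (B2) gives

$$\gamma_0=\frac{w|u|^2}{vL^2},\qquad\frac{\gamma_1(L)}{\gamma_0}=-\frac{\Pi_{ee}+\Lambda\tan^2\alpha}{2w},\qquad\Lambda=\frac1{|u|^2}\sum_{e,e'}u_eu_{e'}\Pi_{ee'}^2 .$$

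Let $k_\mu$ be the momentum along bond direction $\mu$, and put $p_\mu=(1-\cos k_\mu)/\sum_\nu(1-\cos k_\nu)$. Integrals below are normalized averages over the Brillouin zone.

- *Square lattice.* Here $|u|^2=L^2$ and $\Pi_{ee}\to1/2$. The field $u$ is staggered on horizontal bonds, so
$$\Lambda\to\int p_1(k)\,p_1(k+(\pi,\pi))=\frac14\int\frac{1-\cos2k_1}{2-\cos k_1-\cos k_2}=\frac12-\frac1\pi .$$
The last integral is the classical resistance $2-4/\pi$ between the sites $(0,0)$ and $(2,0)$. Thus $\gamma_0=1/\sqrt2$ and $\gamma_1/\gamma_0=-(1-1/\pi)/\sqrt2$.

- *Triangular lattice.* Here $|u|^2=3L^2/2$ and $\Pi_{ee}\to1/3$. The three values of $u_e$ sum to zero, so $\Lambda\to\int(p_1^2-p_1p_2)$. We use Kenyon's formula [19]: for positive angles with $\phi_1+\phi_2+\phi_3=\pi/2$,
$$\int\frac{\tan\phi_1\,(1-\cos k_1)}{\sum_\mu\tan\phi_\mu\,(1-\cos k_\mu)}=\frac{2\phi_1}\pi .$$
Differentiating at $\phi_\mu=\pi/6$ in the direction $(1,-1,0)$ gives $\frac4{\sqrt3}\big(\frac13-\lim\Lambda\big)=\frac2\pi$. Thus $\Lambda\to\frac13-\frac{\sqrt3}{2\pi}$, $\gamma_0=\sqrt3/2$ and $\gamma_1/\gamma_0=-\big(\frac43-\frac{3\sqrt3}{2\pi}\big)$. ∎
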